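\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
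\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ve}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Cubic equations in three and four variables]{On the Integral Hasse Principle for Cubic Equations in Three and Four Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Brauer--Manin obstruction accounts for all failures of the integral Hasse principle on indefinite affine quadric surfaces. We prove the same for the surfaces $yq(x_1,x_2)=G(x_1,x_2)$, where $q=0$ is a hyperbola with irrational asymptotes which meets $G=0$ transversally and in a real point, provided that the field of the asymptotes avoids a finite set depending only on $\deg G$. We deduce that a general cubic polynomial in four variables takes every integer value if its cubic part has a rational zero and its reductions modulo primes are not too degenerate. This applies to a positive proportion of all cubic polynomials in four variables.
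\end{abstract}

\maketitle

\section{Introduction}

Hilbert's 10th problem has a positive answer for quadratic equations and a negative one for quartic equations. For cubic equations it is open, already in three variables (see \cite{Gre26}). Let $g\in\ZZ[x_1,\dots,x_s]$, let $n\in\ZZ$, and let $\V_n$ be the scheme over $\ZZ$ given by
\begin{equation}\label{maineq}
g(x_1,\dots,x_s)=n,
\end{equation}
with generic fibre $V_n$. The integral Hasse principle asserts that \eqref{maineq} is soluble in $\ZZ$ as soon as it is soluble in $\RR$ and in every $\ZZ_p$. For non-singular indefinite quadratic forms and $n\ne0$ it holds when $s\ge4$. When $s=3$ it can fail, but Colliot-Th\'el\`ene and Xu \cite{CTX09} showed that the integral Brauer--Manin obstruction explains each failure. This theorem is what allowed Mitankin \cite{Mit17}, and later Santens \cite{San22}, to count the failures.

The aim of this paper is to prove unconditional results of the same kind for cubic equations in three and four variables. The circle method needs many more variables. Browning and Heath-Brown \cite{BHB09} require $s\ge10$ when the cubic part of $g$ is non-singular, and Bernert \cite{Ber23} treats cubic parts with $h$-invariant at least $14$. In three variables the Brauer--Manin obstruction has been computed for sums of three cubes \cite{CTW12}, where its sufficiency is open, and for Markoff surfaces \cite{LM21,CTWX20}, where it is insufficient although the Hasse principle holds for almost all members of the family \cite{GS22}. Positive results for individual surfaces use pencils of affine conics. They are often conditional on Schinzel's hypothesis, as in \cite{Gun13,Mit20}, or they require conics of a special symmetric shape, as in the work of Harpaz \cite{Har19}.

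Our first objects of study are the surfaces $X\subseteq\AA^3$ defined by
\begin{equation}\label{X}
X:\quad y\,q(x_1,x_2)=G(x_1,x_2),
\end{equation}
where $q,G\in\QQ[x_1,x_2]$ and $q$ has degree two. Equations of this shape with $q=x_1x_2$ go back to Mordell \cite{Mor52}. Call a number field \emph{admissible} if all its subfields which are abelian over $\QQ$ are real. This is so if the field has a real place, and also if it has no abelian subfield other than $\QQ$. We assume the following.
\begin{enumerate}
\item[(H1)] The curve $q=0$ is a non-singular conic, and the splitting field of the quadratic part of $q$ is a real quadratic field $K$.
\item[(H2)] The curves $q=0$ and $G=0$ meet transversally in $\AA^2$, and at least one point of their intersection has an admissible residue field.
\end{enumerate}

\begin{theorem}\label{Th1}
For each $d\ge1$ there is a finite set $\cE_d$ of real quadratic fields with the following property. If \emph{(H1)} and \emph{(H2)} hold, $\deg G\le d$ and $K\notin\cE_d$, then $X$ satisfies strong approximation with Brauer--Manin obstruction away from $\infty$. In particular, the Brauer--Manin obstruction is the only obstruction to the integral Hasse principle on any model of $X$ over $\ZZ$.
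\end{theorem}

When $d=3$ these are affine cubic surfaces whose projective closure has an ordinary double point at infinity. The exceptional set is of the same nature as the one in Heath-Brown's theorem \cite{HB86} on Artin's primitive root conjecture. We expect it to be empty, but we can neither prove this nor decide whether a given field belongs to it.

In four variables the exceptional set does no harm, because the field can be varied. From now on $g=F+F_2+F_1+F_0$ is a cubic polynomial in four variables with integer coefficients, written as the sum of its homogeneous parts, and $D\subseteq\PP^3$ is the cubic surface $F=0$. For a non-singular zero $Q$ of $F$ over any field, write
\begin{equation}\label{expand}
g(\x+yQ)=g(\x)+y\,q_Q(\x)+y^2\lambda_Q(\x).
\end{equation}
The affine hyperplane $H_Q:\lambda_Q=0$ is tangent to $V_n$ at the point at infinity $Q$. It is stable under translation by $Q$, and $q_Q$ descends to a polynomial of degree at most two on the plane $H_Q/\langle Q\rangle$. We always regard $q_Q$ in this way, and its \emph{rank} is the rank of its homogenisation as a ternary quadratic form. By \eqref{expand}, the surface $V_n\cap H_Q$ has the shape \eqref{X}. We say that $g$ is \emph{general} if the following conditions hold over $\overline\QQ$.
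\begin{enumerate}
\item[(G1)] The surface $D$ is non-singular and its parabolic curve, where the quadratic part of $q_Q$ has zero discriminant, is reduced.
\item[(G2)] The rank of $q_Q$ is at least $2$ for all $Q\in D$, and is $3$ for some $Q\in D$.
\item[(G3)] On each line of $D$, the restrictions of $F_2$ and of the partial derivatives of $F$ span the space of binary quadratic forms.
\item[(G4)] The critical points of $g$ are non-degenerate and have distinct critical values.
\end{enumerate}
These conditions do not involve $F_0$, and they hold on a dense Zariski open set of polynomials (see \S\ref{SUR}).

A point of $\V_n(\ZZ_p)$ is called \emph{tangential} if it is a non-singular point of $V_n\cap H_Q$ for some $Q\in D(\QQ_p)$. For general $g$, such points exist for all $n$ and for all $p$ outside a finite set depending only on $g$. Our second result is a local--global principle for them.

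\begin{theorem}\label{Th2}
Let $g$ be general, let $n\in\ZZ$, and suppose that $D$ satisfies weak approximation. If $\x_p\in\V_n(\ZZ_p)$ is tangential for every prime $p$, then $(\x_p)$ lies in the closure of $\V_n(\ZZ)$ in $\prod_p\V_n(\ZZ_p)$. In particular, $\V_n(\ZZ)\ne\emptyset$.
\end{theorem}

The hypothesis on $D$ holds, for instance, when $D$ is rational over $\QQ$. Under a condition on the reductions of $g$, a single rational point on $D$ is enough. We say that $g$ has \emph{mild reduction} at $p$ if every non-trivial zero $Q$ of $F$ over $\FF_p$ satisfies one of the following:
\begin{enumerate}
\item[(M1)] $Q$ is non-singular and $q_Q$ takes a non-zero value on $H_Q(\FF_p)$;
\item[(M2)] $Q$ is a double point whose tangent cone is given by a quadratic form irreducible over $\FF_p$.
\end{enumerate}
A general polynomial has mild reduction at all but finitely many primes.

\begin{theorem}\label{Th3}
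Let $g$ be general, with mild reduction at every prime. If $F$ has a non-trivial rational zero, then $g(\ZZ^4)=\ZZ$.
\end{theorem}

Browning and Zanoli \cite{BZ26} have shown that $99.99\%$ of cubic surfaces have a rational point. Define the height of $g$ to be the largest of the Euclidean norms of the coefficient vectors of $F$, $F_2$, $F_1$ and $F_0$. We then obtain the following consequence.

\begin{corollary}\label{Cor}
When ordered by height, more than one eighth of all cubic polynomials in four variables take every integer value.
\end{corollary}

We stress that these results fall short of the full integral Hasse principle in four variables. At finitely many primes our local conditions can be stronger than solubility in $\ZZ_p$. Moreover, (G2) excludes homogeneous polynomials, so nothing is claimed about sums of four cubes.

To prove Theorem~\ref{Th1} we look for an integral point on a conic $q=t$ at which $t$ divides $G$. The units of $K$ act on this conic. If the fundamental unit is nearly a primitive root modulo the prime factors of $t$, they move a suitable integral point into the required residue class modulo $t$. Two difficulties arise. Artin's conjecture is open, and the conic must have an integral point in the first place, which is a sieve condition on a shift of $t$. The methods of Gupta and Murty \cite{GM84} and of Heath-Brown \cite{HB86} supply many suitable primes for all but finitely many $K$, but they say nothing about the distribution of these primes. We therefore take $t$ to be a fixed multiple of $p_1p_2$, and show that Iwaniec's half-dimensional sieve argument \cite{Iwa72} works when $p_1$ and $p_2$ run over \emph{arbitrary} sets of this density. Ideal classes are adjusted by means of split prime factors of the norm, as in \cite{Mit20}.

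The plan of the paper is the following. In \S\ref{IBM} we describe the relevant Brauer classes and state two analytic propositions. These propositions and Theorem~\ref{Th1} are proved in \S\ref{SA}. Theorem~\ref{Th2} is proved in \S\ref{WA}, and Theorem~\ref{Th3} and Corollary~\ref{Cor} are proved in \S\ref{SUR}.

\section{The integral Brauer--Manin obstruction}\label{IBM}

We follow \cite[\S1]{CTX09}. For a smooth variety $X$ over $\QQ$, let $X(\A)^{\Br}$ be the set of ad\`elic points $(P_v)$ such that $\sum_v\inv_v\alpha(P_v)=0$ for all $\alpha\in\Br X$. It contains $X(\QQ)$. Let $\A_f$ be the ring of finite ad\`eles. One says that $X$ satisfies strong approximation with Brauer--Manin obstruction away from $\infty$ if $X(\QQ)$ is dense in the image of $X(\A)^{\Br}$ in $X(\A_f)$. If $\X$ is a separated model of finite type over $\ZZ$, then $\prod_p\X(\ZZ_p)$ is open in $X(\A_f)$. Thus this property implies that $\X(\ZZ)\ne\emptyset$ whenever $X(\RR)\times\prod_p\X(\ZZ_p)$ meets $X(\A)^{\Br}$.

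Let $X$ be given by \eqref{X} and satisfy (H1) and (H2). It is smooth and geometrically integral. Let $L_1,L_2,\dots$ be the residue fields of the closed points of $q=G=0$, with $L_1$ admissible. Their degrees are at most $2\deg G$. Let $L_0$ be the largest abelian extension of $\QQ$ which embeds in every $L_i$, and let $\cB$ be the character group of $\Gal(L_0/\QQ)$. The divisor of $q$ on $X$ consists of one affine line over each $L_i$. Hence, for $\beta\in\cB$, the cyclic algebra $(q,\beta)$ has trivial residues and lies in $\Br X$. The field $L_0$ is real, so these classes vanish on $X(\RR)$. Every point of $X(\A)^{\Br}$ therefore satisfies
\begin{equation}\label{BM}
\sum_{\ell<\infty}\inv_\ell\,(q,\beta)(P_\ell)=0\qquad\text{for all }\beta\in\cB.
\end{equation}
Here and below $\ell$ and $p$ denote primes.

\begin{remark}\label{OnlyB}
Under the hypotheses of Theorem~\ref{Th1} we shall prove that every point of $X(\A_f)$ satisfying \eqref{BM} lies in the closure of $X(\QQ)$. This is the form in which the theorem is used in \S\ref{WA}. When $L_0=\QQ$ it gives strong approximation away from $\infty$, and the integral Hasse principle holds.
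\end{remark}

We close the section with the two analytic results on which the proof rests. Given $\eta>0$, put
\[
\cS(Z)=\{Z<p\le2Z\ :\ (p-1)/2\text{ has no prime factor less than }Z^\eta\}.
\]
For each real quadratic field $K$ fix a unit $\ve_K>1$ of norm $1$. For a number field $L$, let $\cP_{K,L}(Z)$ be the set of $p\in\cS(Z)$ such that $p$ splits in $K$, has a prime factor of degree one in $L$, and $(p-1)/2$ divides the order of $\ve_K$ modulo $p$. Throughout we write $Y_1=Y$ and $Y_2=Y^3$.

\begin{proposition}\label{Artin}
For each $d\ge1$ there are $\eta\in(0,1/10)$ and a finite set $\cE_d$ of real quadratic fields with the following property. If $K\notin\cE_d$ is real quadratic and $L$ is admissible of degree at most $2d$, then there is $\delta_0>0$ such that, for an unbounded set of $Y$,
\[
\#\cP_{K,L}(Y_i)\ge\delta_0\frac{Y_i}{(\log Y_i)^2}\qquad(i=1,2).
\]
\end{proposition}

\begin{proposition}\label{Norms}
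For $\eta\in(0,1/10)$ and $\delta>0$ there is $w_0=w_0(\eta,\delta)$ with the following property. Fix $w\ge w_0$, a positive integer $W$ whose prime factors are exactly the primes $\ell\le w$, and a non-principal real character $\chi$ modulo $W$. Fix positive integers $a,b,e$ such that $be$ has no prime factor exceeding $w$. Fix also finitely many sets $\cL_j$ of primes, each of positive natural density, on which $\chi=1$.

Let $Y$ be sufficiently large in terms of these data. For $i=1,2$, let $\cA_i\subseteq\cS(Y_i)$ lie in a single class modulo $W$ on which $\chi=1$, and assume that
\begin{equation}\label{dense}
\#\cA_i\ge\delta\frac{Y_i}{W}\left(\frac{\log w}{\log Y_i}\right)^2.
\end{equation}
Suppose that $m=(ap_1p_2+b)/e$ is an integer with $\chi(m)=1$ for all $(p_1,p_2)\in\cA_1\times\cA_2$. Then there is such a pair for which
\begin{enumerate}
\item[\emph{(i)}] $\chi(\ell)=1$ for every prime $\ell\mid m$;
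\item[\emph{(ii)}] for each $j$ and each choice of sign, $m$ has a prime factor $\ell\in\cL_j$ with $\leg{p_1}{\ell}=\pm1$;
\item[\emph{(iii)}] $\gcd(p_1-1,p_2-1)=2$.
\end{enumerate}
\end{proposition}

\section{Proof of Theorem~\ref{Th1}}\label{SA}

We first establish the two propositions of \S\ref{IBM}. For Proposition~\ref{Artin} we need the following consequence of the Bombieri--Vinogradov theorem of Murty and Murty \cite{MM87}. Let $N/\QQ$ be a finite Galois extension, and let $C$ be a conjugacy class in its Galois group which meets an abelian subgroup of index at most $\nu$, where $\nu\ge2$. Let $\pi_C(x;f,a)$ count the primes $p\le x$ with Frobenius class $C$ and $p\equiv a\bmod f$. Then, for every $A>0$,
\begin{equation}\label{MM}
\sum_{\substack{f\le x^{1/(\nu+1)}\\ N\cap\QQ(\zeta_f)=\QQ}}\max_{(a,f)=1}\left|\pi_C(x;f,a)-\frac{\#C}{[N:\QQ]}\frac{\pi(x)}{\varphi(f)}\right|\ll_{N,A}\frac{x}{(\log x)^A}.
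\end{equation}

\begin{proof}[Proof of Proposition~\ref{Artin}]
Put $\nu=(2d)!$ and $\eta=1/r$, where the integer $r>10$ is large in terms of $\nu$ alone. Suppose that the conclusion fails for $h=24\nu r^2$ distinct fields $K_1,\dots,K_h$, with corresponding admissible fields $L_1,\dots,L_h$. We derive a contradiction.

Let $N_j$ be the normal closure of $L_j$, and let $M$ be a common multiple of $4$ and of the discriminants of all $K_j$ and $N_j$. Let $\cS'(Z)$ consist of the $p\in\cS(Z)$ with $p\equiv-1\bmod M$. These primes split in every $K_j$. Put
\[
\Xi(Z)=\frac{\pi(2Z)-\pi(Z)}{\varphi(M)}\prod_{\ell<Z^\eta,\ \ell\nmid M}\left(1-\frac1{\ell-1}\right)\gg\frac{Z}{(\log Z)^2}.
\]
Since $L_j$ is admissible, some $\sigma\in\Gal(N_j(\zeta_M)/L_j)$ sends $\zeta_M$ to $\zeta_M^{-1}$. Together with the central subgroup $\Gal(N_j(\zeta_M)/N_j)$, it generates an abelian subgroup of index at most $\nu$ in $\Gal(N_j(\zeta_M)/\QQ)$. The primes whose Frobenius class contains $\sigma$ have density at least $1/(\nu\varphi(M))$. They are $-1$ modulo $M$ and have a factor of degree one in $L_j$. By \eqref{MM}, their level of distribution to moduli coprime to $M$ depends only on $\nu$. We remove the class $1$ modulo each $\ell<Z^\eta$ with $\ell\nmid M$, using the fundamental lemma of the sieve \cite[Ch.~6]{FI10}. For $r$ large in terms of $\nu$, and $Z$ large, this shows that at least $\Xi(Z)/2\nu$ primes of $\cS'(Z)$ have a factor of degree one in $L_j$. In the same way, $\#\cS'(Z)\le2\Xi(Z)$.

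Call $p\in\cS'(Z)$ bad for $j$ if $(p-1)/2$ does not divide the order of $\ve_j=\ve_{K_j}$ modulo $p$. Fix a prime of $K_1\cdots K_h$ above $p$, so that all $\ve_j$ reduce to $\FF_p^*$. As $(p-1)/2$ is odd, $p$ is bad for $j$ precisely when $\ve_j$ is an $\ell$th power in $\FF_p^*$ for some $\ell\mid(p-1)/2$. There are at most $r$ such $\ell$, and each is at least $Z^\eta$. So if $p$ is bad for $r^2$ indices, then some $r$ of the units generate a subgroup of $\FF_p^*$ of order at most $U=2Z^{1-\eta}$.

We now argue as in \cite{GM84}. By the box principle, such a $p$ divides the norm of $\prod\ve_j^{e_j}-1$, where the product is over these $r$ units and the exponents satisfy $|e_j|\le U^{1/r}$ and are not all zero. Units of infinite order in distinct quadratic fields are multiplicatively independent, so this norm is non-zero. It has $O(U^{1/r})$ prime factors, and there are $O(U)$ choices of exponents. Hence only $O(U^{1+1/r})=O(Z^{1-\eta^2})$ primes are bad for $r^2$ or more indices.

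If $b_j(Z)$ counts the primes which are bad for $j$, it follows that $\sum_jb_j(Z)\le3r^2\,\Xi(Z)$ for large $Z$. For every large $Y$ there is thus an index $j$ with
\[
\frac{b_j(Y_1)}{\Xi(Y_1)}+\frac{b_j(Y_2)}{\Xi(Y_2)}\le\frac{6r^2}{h}=\frac1{4\nu}.
\]
For this index, $\#\cP_{K_j,L_j}(Y_i)\ge\Xi(Y_i)/4\nu$ for $i=1,2$. Some $j$ occurs for an unbounded set of $Y$, which is the required contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Norms}]
Implied constants may depend on all the fixed data unless a subscript says otherwise. We take $w_0\ge5$ and put
\[
R=Y^4,\quad z_0=(\log R)^{20},\quad\theta=(\log\log R)^{-4},\quad\Delta=R^{1/2-\theta},\quad z=R^{1/2-2\theta}.
\]
Thus $m\asymp R$. Let $\cI$ be the set of primes $\ell\nmid a$ with $\chi(\ell)=-1$. Since $m$ is coprime to $W$, and hence to $a$, condition (i) says that $m$ has no prime factor in $\cI$.

\medskip\noindent\emph{Distribution in progressions.}
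Let $A=\#\cA_1\#\cA_2\gg R(\log R)^{-4}$. For a squarefree product $d$ of primes of $\cI$, let $A_d$ be the number of pairs with $d\mid m$. Such a $d$ is coprime to $abep_1p_2$, so
\[
A_d=\frac1{\varphi(d)}\sum_{f\mid d}E(f),\qquad
E(f)=\sum_{\substack{\psi\bmod f\\ \text{primitive}}}\psi(a)\overline\psi(-b)\,\Sigma_1(\psi)\Sigma_2(\psi),
\]
where $\Sigma_i(\psi)=\sum_{p\in\cA_i}\psi(p)$. Note that $E(1)=A$. The large sieve and Cauchy's inequality give
\[
\frac1\Phi\sum_{\Phi<f\le2\Phi}|E(f)|\ll R^{1/2}\left(\frac{R^{1/2}}{\Phi}+R^{3/8}+\Phi\right).
\]
Summing over dyadic ranges, we obtain
\begin{equation}\label{BV}
\sum_{d\le R^{1/2}/z_0}\Bigg|A_d-\frac1{\varphi(d)}\sum_{f\mid d,\ f\le z_0}E(f)\Bigg|\ll\frac{R(\log R)^3}{z_0}.
\end{equation}

No Siegel--Walfisz theorem is available for the sets $\cA_i$. In its place we prove that
\begin{equation}\label{small}
\sum_{\Phi<f\le2\Phi}|E(f)|\ll_\eta\delta^{-1}A(\log\Phi)^2\qquad(w\le\Phi\le z_0).
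\end{equation}
Let $\omega(n)=\sum_{d\mid n(n-1)}\lambda_d$, where $(\lambda_d)$ is an upper bound sieve of level $Y_i^{1/2}$, with $|\lambda_d|\le1$, for the primes in $(2\Phi,Y_i^\eta)$. Then $\omega\ge0$, and $\omega=1$ on $\cA_i$. Let $n$ run over the integers of $(Y_i,2Y_i]$ in the class modulo $W$ which contains $\cA_i$. For large $Y$,
\[
\sum_n\omega(n)\ll_\eta\frac{Y_i}{W}\left(\frac{\log\Phi}{\log Y_i}\right)^2\le\delta^{-1}(\log\Phi)^2\,\#\cA_i,
\]
by \eqref{dense}. Let $\psi\ne\psi'$ be primitive characters with conductors at most $2\Phi$ and coprime to $W$. Then $\psi\overline{\psi'}$ is non-principal to a modulus at most $4\Phi^2$, which is coprime to $Wd$ whenever $\lambda_d\ne0$. Its sum over any segment of a progression modulo $Wd$ is at most $4\Phi^2$ in absolute value. Therefore $\sum_n\omega(n)\psi(n)\overline{\psi'}(n)\ll Y_i^{2/3}$. Expanding the square, we find for any complex numbers $c_\psi$ indexed by these characters that
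\[
\sum_{p\in\cA_i}\Big|\sum_\psi c_\psi\psi(p)\Big|^2\le\sum_n\omega(n)\Big|\sum_\psi c_\psi\psi(n)\Big|^2\ll_\eta\delta^{-1}(\log\Phi)^2\,\#\cA_i\sum_\psi|c_\psi|^2.
\]
By duality $\sum_\psi|\Sigma_i(\psi)|^2\ll_\eta\delta^{-1}(\log\Phi)^2(\#\cA_i)^2$, and \eqref{small} follows from Cauchy's inequality.

\medskip\noindent\emph{The lower bound.}
Let $\Pi$ be the product of the primes of $\cI$ up to $z_0$, and put
\[
\cX=\sum_{d_0\mid\Pi}\frac{\mu(d_0)}{\varphi(d_0)}\sum_{f\mid d_0,\ f\le z_0}E(f)
=\prod_{\ell\mid\Pi}\left(1-\frac1{\ell-1}\right)\sum_{f\mid\Pi,\ f\le z_0}E(f)\prod_{\ell\mid f}\frac{-1}{\ell-2}.
\]
The last product is at most $f^{-1/2}$ in absolute value, and each $f>1$ in the sum exceeds $w$. By \eqref{small}, the terms with $f>1$ contribute $O_\eta(\delta^{-1}Aw^{-1/3})$ to that sum. We choose $w_0$ so that this is at most $A/2$. Then
\begin{equation}\label{XX}
\cX\ge\frac A2\prod_{\ell\mid\Pi}\left(1-\frac1{\ell-1}\right).
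\end{equation}

For a squarefree product $d$ of primes of $\cI$ exceeding $z_0$, let $A'_d$ count the pairs with $d\mid m$ and $(m,\Pi)=1$. With $J=\lfloor(\log\log R)^2\rfloor$, Bonferroni's inequalities give
\[
\Bigg|A'_d-\sum_{\substack{d_0\mid\Pi\\ \Omega(d_0)<J}}\mu(d_0)A_{d_0d}\Bigg|\le\sum_{\substack{d_0\mid\Pi\\ \Omega(d_0)=J}}A_{d_0d},
\]
where $\Omega$ counts prime factors. If $d\le\Delta$, then $d_0d\le z_0^J\Delta\le R^{1/2}/z_0$, so \eqref{BV} applies. A divisor $f\le z_0$ of $d_0d$ divides $d_0$. Moreover $\sum_{f\le z_0}|E(f)|\le z_0^2A$, while
\[
\sum_{d_0\mid\Pi,\ \Omega(d_0)\ge J}\frac1{\varphi(d_0)}\le2^{-J}\prod_{\ell\le z_0}\left(1+\frac2{\ell-1}\right)
\]
is smaller than any fixed negative power of $\log R$. Consequently
\[
\sum_{d\le\Delta}\left|A'_d-\frac{\cX}{\varphi(d)}\right|\ll\frac{R}{(\log R)^{10}}.
\]
The half-dimensional sieve \cite[Theorem~11.13 and Ch.~14]{FI10} now shows that the number of pairs for which $m$ has no prime factor in $\cI$ below $z$ is at least
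\[
\cX\prod_{\substack{z_0<\ell<z\\ \ell\in\cI}}\left(1-\frac1{\ell-1}\right)\left(f_{1/2}(s)+O\big((\log\Delta)^{-1/6}\big)\right)+O\left(\frac R{(\log R)^{10}}\right).
\]
Here $s=\log\Delta/\log z\ge1+2\theta$, and $f_{1/2}(s)\gg(s-1)^{1/2}$ for $1\le s\le2$. Call these pairs \emph{sifted}. By \eqref{XX}, their number is
\begin{equation}\label{lower}
\gg\theta^{1/2}\,\#\cA_1\,Y_2(\log R)^{-5/2}.
\end{equation}
It remains to show that only a negligible part of them violates (i), (ii) or (iii).

\medskip\noindent\emph{Condition \emph{(i)}.}
As $\chi(m)=1$ and $z^3>m$, a sifted pair violating (i) has $m=\ell_1\ell_2m'$, with $z\le\ell_1\le\ell_2$ in $\cI$, and with $m'\ll R^{4\theta}$ composed of primes on which $\chi=1$. Fix $p_1$ and $d=\ell_1m'\ll R^{1/2+2\theta}$. Then $p_2$ lies in one class modulo $d$, and $Y_2/d\ge R^{1/5}$. For each $\ell<R^{\eta/2}$ not dividing $Wadp_1(ap_1+b)$, the prime $p_2$ avoids the three distinct classes $0$, $1$ and $-b/(ap_1)$ modulo $\ell$. The omitted primes divide an integer of size $R^{O(1)}$. An upper bound sieve therefore leaves
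\[
\ll\frac{Y_2}{d}\left(\frac{\log\log R}{\log R}\right)^3
\]
values of $p_2$. By Mertens' estimates, $\sum1/\ell_1\ll\theta$ and $\sum1/m'\ll(\theta\log R)^{1/2}$. The ratio of the total to \eqref{lower} is thus $O(\theta(\log\log R)^3)=o(1)$.

\medskip\noindent\emph{Condition \emph{(ii)}.}
Let $s_j(n)=\sum\ell^{-1}\leg n\ell$, summed over $\ell\in\cL_j$ with $z_0<\ell<R^{\eta/2}$. Expanding the square and using periodicity, we get
\[
\sum_{n\le2Y}s_j(n)^2\ll Y/z_0+R^\eta\ll Y/z_0.
\]
After discarding $O(R/z_0)$ pairs we may thus assume that $|s_j(p_1)|\le1$ for all $j$. For either sign, the primes $\ell<R^{\eta/2}$ of $\cL_j$ at which $\leg{p_1}\ell$ has that sign then have reciprocal sum at least $\kappa\log\log R$, for a fixed $\kappa>0$. Suppose that none of them divides $m$. We sieve $p_2$ as before with $d=1$, removing the third class only at these primes and at those of $\cI$. This leaves $O(Y_2(\log\log R)^3(\log R)^{-5/2-\kappa})$ values for each $p_1$, which is negligible compared with \eqref{lower}.

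\medskip\noindent\emph{Condition \emph{(iii)}.}
If this fails, then $p_2\equiv1$ modulo one of the at most $1/\eta$ prime factors of $(p_1-1)/2$. Each of them is at least $Y^\eta$, so this happens for $O(RY^{-\eta})$ pairs.
\end{proof}

We turn to Theorem~\ref{Th1}, in the form given in Remark~\ref{OnlyB}. After an affine change of variables over $\QQ$ we may identify $(x_1,x_2)$ with an element $\xi$ of $K$ and write \eqref{X} as
\[
yt=G(\xi),\qquad t=\Nm(\xi)-k,
\]
where $\Nm$ is the norm from $K$ and $k\in\QQ^*$. Integrality will refer to the lattice $\mathcal O_K\times\ZZ$. Let $T$ be the torus $\Nm(\xi)=1$, and let $\chi$ be the quadratic character of $K$.

Apply Proposition~\ref{Artin} to $K$ and $L_1$. Let $W$ be any modulus whose prime factors are the primes up to some $w$. For large $Y$, the set $\cS(Y_i)$ meets $O(W/(\log w)^2)$ classes modulo $W$, with an absolute implied constant. Hence there is $\delta>0$, \emph{independent of $w$ and $W$}, with the following property: there are classes $a_1,a_2$ modulo $W$ such that the sets
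\begin{equation}\label{Ai}
\cA_i=\{p\in\cP_{K,L_1}(Y_i)\ :\ p\equiv a_i\bmod W\}
\end{equation}
satisfy \eqref{dense} for an unbounded set of $Y$.

\medskip\noindent\emph{Local preparations.}
Let $(P_\ell)\in X(\A_f)$ satisfy \eqref{BM}. Take $w\ge w_0(\eta,\delta)$ so large that each $\ell>w$ is unramified in $K$ and in all $L_i$, and contributes nothing to \eqref{BM}. We also ask that $k$ be a unit at each such $\ell$, and that $P_\ell$, the coefficients of $G$ and the points $q=G=0$ be integral there. Given open neighbourhoods $\Omega_\ell$ of $P_\ell$ for $\ell\le w$, we must find a rational point which lies in all of them and is integral at every $\ell>w$.

Let $\xi_\ell$ and $t_\ell$ be the values of $\xi$ and $t$ at $P_\ell$. Moving the points slightly, we may assume that $t_\ell(t_\ell+k)\ne0$ for $\ell\le w$. Choose compact open subgroups $U_\ell\subseteq T(\QQ_\ell)$ for $\ell\le w$, and a modulus $W$ as above divisible by $4$ and by the conductors of $K$ and $L_0$, such that the following holds. Whenever $t\in t_\ell(1+W\ZZ_\ell)$, there is $s_\ell\in\ZZ_\ell^*$ with
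\begin{equation}\label{near}
t+k=s_\ell^2(t_\ell+k),\qquad\text{and}\qquad(\xi,G(\xi)/t)\in\Omega_\ell\ \text{ for all }\xi\in s_\ell\xi_\ell U_\ell.
\end{equation}
Fix $a_1$ and $a_2$ as in \eqref{Ai}.

\medskip\noindent\emph{Choice of the conic.}
Put $c_0=\pm\prod_{\ell\le w}\ell^{v_\ell(t_\ell)}$, with the sign of $k$. Let $u\in(\ZZ/W\ZZ)^*$ be the class of $(t_\ell/c_0)_{\ell\le w}$. For $\beta\in\cB$ the algebra $(c_0,\beta)$ is split at $\infty$ and at all $\ell>w$. By \eqref{BM} and global reciprocity, $u$ lies in the subgroup $\Gamma$ of $(\ZZ/W\ZZ)^*=\Gal(\QQ(\zeta_W)/\QQ)$ which fixes $L_0$.

Let $\Gamma_i$ be the subgroup fixing $L_i\cap\QQ(\zeta_W)$. The groups $\Gamma_i$ generate $\Gamma$. Every prime $\ell>w$ with a factor of degree one in $L_i$ lies in $\Gamma_i$, and by Chebotarev's theorem every class of $\Gamma_i$ contains infinitely many such primes. In particular $a_1,a_2\in\Gamma$. We can therefore fix a product $c$ of distinct primes exceeding $w$, each having a factor of degree one in some $L_i$, with $ca_1a_2\equiv u\bmod W$. For $(p_1,p_2)\in\cA_1\times\cA_2$ set
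\[
t=c_0c\,p_1p_2,\qquad m=|t+k|\prod_{\ell\le w}\ell^{-v_\ell(t_\ell+k)}.
\]
Then \eqref{near} holds for all $\ell\le w$. So $m$ is an integer coprime to $W$, and it has the shape required in Proposition~\ref{Norms}. The number $t+k$ is a local norm from $K$ at $\infty$ and at all $\ell\le w$, whence $\chi(m)=1$ by Hilbert reciprocity.

Let $\psi$ be the quadratic character of $\QQ(\sqrt{-kc_0c})$. Our choice of sign makes $\psi$ odd. Let $M$ be a power of $Wc$ which is divisible by the conductor of $\psi$, and so large that for $\ell\le w$ the group $U_\ell$ contains all elements of $T(\QQ_\ell)$ congruent to $1$ modulo $M$. Let $h$ be the order of the narrow ray class group of $K$ modulo $M$. For each ray class, the primes which are norms of prime ideals in that class form a set of positive density. We divide it into $4h$ disjoint subsets of positive density, and take all the sets so obtained as the $\cL_j$.

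All these data are independent of $Y$. We take $Y$ large and let $(p_1,p_2)$ be a pair supplied by Proposition~\ref{Norms}. Note that $p_1\equiv p_2\equiv3\bmod4$.

We choose a point $\xi'_\ell$ on the conic $\Nm(\xi)=t+k$ over each $\QQ_\ell$. For $\ell\le w$ take $\xi'_\ell=s_\ell\xi_\ell$. For $\ell\mid cp_1p_2$ the equations $\Nm(\xi)=k$ and $G(\xi)=0$ have a common solution modulo $\ell$, because $\ell$ has a factor of degree one in some $L_i$. By Hensel's lemma it lifts to an integral point $\xi'_\ell$ of the conic. For the remaining $\ell$ take any integral point; one exists since $\ell$ is unramified, and is split if it divides $m$. By the Hasse norm theorem the conic also has a rational point $\xi^*$.

\medskip\noindent\emph{The class group.}
For $\ell\mid c$ let $U_\ell$ be the kernel of $T(\ZZ_\ell)\to T(\FF_\ell)$. For $\ell=p_1,p_2$ let $U_\ell$ be the inverse image of the squares in $T(\FF_\ell)\cong\FF_\ell^*$. For all other $\ell>w$ let $U_\ell=T(\ZZ_\ell)$. Put
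\[
\mathcal C=T(\A_f)\big/\,T(\QQ)\textstyle\prod_\ell U_\ell.
\]
For a fractional ideal $\fa$ coprime to $Mp_1p_2$, let $[\fa]\in\mathcal C$ be the class of $x/\bar x$, where $x$ is a finite id\`ele generating $\fa$ with component $1$ at the primes dividing $Mp_1p_2$. By Hilbert's Theorem 90 and weak approximation, $\fa\mapsto[\fa]$ is surjective.

If $x\in K^*$ is coprime to $p_1p_2$, satisfies $x\equiv1\bmod M$, and has $\Nm(x)$ a square modulo $p_1$ and modulo $p_2$, then $x/\bar x\in U_\ell$ for all $\ell\mid Mp_1p_2$. Hence $[(x)]=1$. It follows that $[\fa]$ depends only on the narrow ray class of $\fa$ modulo $M$ and on the two symbols $\leg{\Nm\fa}{p_i}$. In particular $\#\mathcal C\le4h$.

\begin{lemma}\label{mix}
For each $\gamma\in\mathcal C$ there are $4h$ prime ideals $\fl$, lying over distinct prime factors of $m$, with $[\fl]=\gamma$.
\end{lemma}

\begin{proof}
Consider the character $\rho(\fa)=\psi(\Nm\fa)\leg{\Nm\fa}{p_1p_2}$. If $\ell\mid m$, then $-kc_0c\,p_1p_2=-kt\equiv k^2\bmod\ell$. As $p_1p_2\equiv1\bmod4$, quadratic reciprocity gives $\rho(\fl)=1$ for each $\fl$ above $\ell$.

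Take $x\in\mathcal O_K$ of negative norm with $x\equiv1\bmod Mp_1p_2$. Then $[(x)]=1$. The ideal $(x)$ has norm congruent to $-1$ modulo $Mp_1p_2$, and $\psi$ is odd, so $\rho((x))=-1$. We may therefore write $\gamma=[\fa]$ with $\rho(\fa)=1$.

The norms of the ideals in the ray class of $\fa$ are constant modulo $M$, and so modulo $4$. By Proposition~\ref{Norms}(ii) and quadratic reciprocity, this class contains $4h$ prime ideals $\fl$ over distinct prime factors of $m$ with $\leg{\Nm\fl}{p_1}=\leg{\Nm\fa}{p_1}$. Since $\rho(\fl)=\rho(\fa)$, the symbols at $p_2$ agree as well. Hence $[\fl]=[\fa]$.
\end{proof}

Apply the lemma to the class $\gamma$ of $(\xi'_\ell/\xi^*)_\ell$. At each of the $4h$ primes, $\xi'_\ell$ is divisible by $\fl$ or by $\bar\fl$. Exchanging one such factor for its conjugate gives another integral point of the conic, and multiplies the class by $\gamma^{\pm1}$. By making any subset of these exchanges we obtain $4h+1$ consecutive powers of $\gamma$, one of which is trivial. After this modification there is $\xi\in K$ with
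\begin{equation}\label{xi}
\Nm(\xi)=t+k,\qquad\xi\in\xi'_\ell U_\ell\quad\text{for all }\ell.
\end{equation}

\medskip\noindent\emph{The action of the units.}
Fix an even $j>0$, independent of $Y$, with $\ve_K^j\equiv1\bmod M$. Multiplication by $\ve_K^j$ preserves \eqref{xi}. The squares in $T(\FF_{p_i})$ form a cyclic group of order $(p_i-1)/2$, which is coprime to $j$ for large $Y$. By the definition of $\cP_{K,L_1}$, the unit $\ve_K^j$ generates this group. By Proposition~\ref{Norms}(iii), it generates the product of the two groups. Multiplying $\xi$ by a power of $\ve_K^j$, we can thus arrange that $\xi\equiv\xi'_\ell\bmod\ell$ for $\ell=p_1,p_2$. The same congruence already holds for $\ell\mid c$.

It follows that $cp_1p_2$ divides $G(\xi)$. The rational point $(\xi,G(\xi)/t)$ of $X$ is therefore integral at every $\ell>w$, and it lies in $\Omega_\ell$ for $\ell\le w$ by \eqref{near}. Theorem~\ref{Th1} is proved.

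\section{Proof of Theorem~\ref{Th2}}\label{WA}

In this section $g$ is general and $n\in\ZZ$ is fixed. Let $\overline V\subseteq\PP^4$ be the closure of $V_n$. For $Q\in D$, the restriction of $g-n$ to $H_Q$ has the form $yq_Q-G_Q$ in suitable coordinates, with $\deg G_Q\le3$. The closures of the conic $q_Q=0$ and the cubic $G_Q=0$, defined by homogenising in degrees two and three, intersect in a scheme $Z_Q\subseteq\PP^2$. This is the scheme of lines on $\overline V$ through $Q$.

Let $D^+$ be the set of $Q\in D(\RR)$ for which the quadratic part of $q_Q$ has positive discriminant and $Z_Q$ has an isolated reduced real point. It is open in $D(\RR)$, by the implicit function theorem.

\begin{lemma}\label{real}
The surface $D$ contains a real line $\Lambda$, and all but at most two points of $\Lambda(\RR)$ lie in $D^+$.
\end{lemma}

\begin{proof}
One of the $27$ lines is real, since $27$ is odd. For $Q\in\Lambda(\RR)$, the tangent plane to $D$ at $Q$ cuts out $\Lambda$ and a conic. These cross transversally at $Q$ unless $Q$ is one of the two ramification points of the Gauss map on $\Lambda$. Away from these points, the quadratic part of $q_Q$ is thus a product of two non-proportional real linear forms. The tangent space of $Z_Q$ at the point $\Lambda$ is $H^0(\Lambda,N_{\Lambda/\overline V}(-1))$. If $\Lambda$ is given by $x_3=x_4=0$, this is the space of linear relations between the restrictions to $\Lambda$ of $\partial F/\partial x_3$, $\partial F/\partial x_4$ and $F_2$. It is zero by (G3).
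\end{proof}

By (G1) and (G2) there is a finite set $S_g$ of primes, containing those less than $31$, with the following property. For $p\notin S_g$ the reduction of $D$ is non-singular, and $q_Q$ has rank at least $2$ at each of its points. The set $S_g$ does not depend on $n$.

\begin{lemma}\label{cosets}
Let $p\notin S_g$ and let $Q\in\ZZ_p^4$ be a primitive zero of $F$. Then every coset of the sixth powers in $\ZZ_p^*$ contains a value $q_Q(\x)$ with $\x\in\V_n(\ZZ_p)\cap H_Q$. Such a point $\x$ is tangential.
\end{lemma}

\begin{proof}
Modulo $p$ the conic $q_Q=0$ is reduced, so $q_Q$ restricts to a non-constant separable polynomial on some line over $\FF_p$. By Weil's bound for character sums, this polynomial takes values in a given coset at least $(p-2-5\sqrt p)/6>0$ times. Lift such a point to $\x_0\in H_Q(\ZZ_p)$ and put $\x=\x_0+yQ$, with $y=(n-g(\x_0))/q_Q(\x_0)$. Then $g(\x)=n$ by \eqref{expand}, and the derivative of $g$ at $\x$ in the direction $Q$ is the unit $q_Q(\x_0)$.
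\end{proof}

The next lemma lets us move a rational point of $D$ while keeping Hilbert's irreducibility theorem at our disposal. It combines the chord construction, used for approximation by Swinnerton-Dyer \cite{SD01}, with a ramification argument of the kind introduced by Corvaja and Zannier \cite{CZ17}. By a \emph{cover} we mean a dominant generically finite rational map from a geometrically integral surface over $\QQ$.

\begin{lemma}\label{move}
Let $Q_0\in D(\QQ)$, and let finitely many covers of $D$ be given. Then there is a cover $\phi:\AA^2\dashrightarrow D$, and a point $u_0\in\QQ^2$ with $\phi(u_0)=Q_0$, such that the generic pull-back under $\phi$ of each given cover is geometrically integral.
\end{lemma}

\begin{proof}
Since $D(\QQ)\ne\emptyset$, there is a cover $\phi_0:\AA^2\dashrightarrow D$ (see \cite{Kol02}). Let $N_0$ be the Galois closure of the corresponding extension of $\overline\QQ(D)$. Let $N_1$ be a finite Galois extension of $\overline\QQ(D)$ containing the function fields of the given covers. Let $B_0,B_1\subseteq D$ be the branch curves of $N_0$ and $N_1$.

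For $P\in D$, let $\sigma_P$ be the birational involution which sends $P'$ to the third point of $D$ on the line $PP'$. Put $P=\sigma_{Q_0}(\phi_0(u_0))$ and $\phi=\sigma_P\circ\phi_0$. For $u_0$ in a dense open set we have $\phi(u_0)=Q_0$, and the points $P$ so obtained are Zariski dense. Choose a point $P'$ on each component of $B_1$. As $\sigma_P(P')=\sigma_{P'}(P)$, we can choose $u_0$ so that $\sigma_P$ is defined at each $P'$ and maps it outside $B_0$. Then $\sigma_P^*N_0$ is unramified along every component of $B_1$, so $N_1\cap\sigma_P^*N_0$ is unramified along every curve on $D$. Since $D$ is geometrically simply connected, purity of the branch locus shows that this intersection is $\overline\QQ(D)$. The two Galois extensions are thus linearly disjoint, and the second contains the function field defined by $\phi$.
\end{proof}

Theorems~\ref{Th2} and~\ref{Th3} both follow from the next result.

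\begin{proposition}\label{Key}
Let $S\supseteq S_g$ be a finite set of primes and let $Q_0\in D(\QQ)\cap D^+$. For each $p\in S$, let $\x_p\in\V_n(\ZZ_p)$ be a non-singular point of $V_n\cap H_{Q_0}$. Then $\V_n(\ZZ)$ contains points arbitrarily close to $(\x_p)_{p\in S}$.
\end{proposition}

\begin{proof}
We use two covers of $D$. The first is obtained by extracting a square root of the discriminant of the quadratic part of $q_Q$. It is geometrically integral by (G1). The second is the Fano surface of lines on $\overline V$, mapped to $D$ by sending a line to its point at infinity. By (G1) and (G4), the threefold $\overline V$ is smooth or has a single ordinary double point. Its Fano surface is therefore geometrically integral \cite[\S\S7--9]{CG72}. Over a point $Q$ on no line of $D$ the fibre is $Z_Q$, so this is a cover of degree $6$.

Let $E$ be the compositum of the fields in $\cE_3$ and of all quadratic and cyclic cubic fields unramified at the primes outside $S$. It is a number field. Take $\phi$ and $u_0$ as in Lemma~\ref{move}. For $u\in\QQ^2$ outside a thin set, the fibres of both covers above $Q=\phi(u)$ are integral and stay so over $E$, and $q_Q$ has rank $3$. The complement of a thin set is dense in $\RR^2\times\prod_{p\in S}\QQ_p^2$ (see \cite[Ch.~3]{Ser08}). We may thus take $Q$ as close to $Q_0$ as we wish at $\infty$ and at the primes of $S$. Then $Q\in D^+$, and by the implicit function theorem the surface $X=V_n\cap H_Q$ has a point $P_p\in\V_n(\ZZ_p)$ close to $\x_p$ for each $p\in S$.

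The quadratic part of $q_Q$ splits over a real quadratic field $K\notin\cE_3$. Also $Z_Q=\Spec L$, where $L$ is a sextic field with a real place and $L\cap E=\QQ$. This closed point lies in the affine plane, since the conic has only two points at infinity. Hence $X$ satisfies (H1) and (H2).

It remains to choose $P_p\in\V_n(\ZZ_p)\cap H_Q$ for $p\notin S$ so that \eqref{BM} holds. Represent $Q$ by a primitive integer vector. The left side of \eqref{BM}, as a function of $\beta$, is an element of $\Gal(L_0/\QQ)$, a group of order dividing $6$. By Lemma~\ref{cosets} and local class field theory, the contribution of a prime $p\notin S$ can be made equal to any element of the inertia group at $p$. These inertia groups generate $\Gal(L_0/\QQ)$, because their common fixed field is contained in $L\cap E=\QQ$. So \eqref{BM} can be satisfied, and Remark~\ref{OnlyB} provides the required integral points.
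\end{proof}

To deduce Theorem~\ref{Th2}, let $S\supseteq S_g$ be finite, and for $p\in S$ let $\x_p$ be a non-singular point of $V_n\cap H_{Q_p}$. By Lemma~\ref{real} and weak approximation, there is $Q_0\in D(\QQ)\cap D^+$ close to $Q_p$ for all $p\in S$. Then $V_n\cap H_{Q_0}$ has a non-singular point close to $\x_p$ for each $p\in S$, and Proposition~\ref{Key} applies. This proves Theorem~\ref{Th2}.

\section{Proof of Theorem~\ref{Th3}}\label{SUR}

We replace weak approximation on $D$ by weak approximation on a rational curve in $D$. If $P\in D(\QQ)$ lies on no line of $D$, then the tangent plane at $P$ cuts out a geometrically irreducible cubic $C_P$, singular at $P$. The lines through $P$ in that plane parametrise $C_P$ by $\PP^1$.

\begin{lemma}\label{smoothred}
If $g$ has mild reduction at $p$, then the image of $\PP^1(\QQ_p)$ in $C_P$ contains a point whose reduction is a non-singular zero of $F$ modulo $p$.
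\end{lemma}

\begin{proof}
Choose a basis of the lattice of integral vectors in the tangent plane, beginning with $P$. On this lattice $F=yq_0(\xi)+f_0(\xi)$, where $q_0$ and $f_0$ are binary forms of degrees $2$ and $3$. The parametrisation is $\xi\mapsto(-f_0(\xi):q_0(\xi)\xi)$.

Suppose first that $q_0\not\equiv0\bmod p$. Then $q_0(\xi)$ is a unit for some $\xi\in\ZZ_p^2$. At the corresponding point $\partial F/\partial y$ is a unit, as required.

Now suppose that $q_0\equiv0\bmod p$. Then $P$ has non-singular reduction, for otherwise the tangent cone would contain a plane over $\FF_p$, contrary to (M2). Also $f_0\not\equiv0\bmod p$. Indeed, otherwise $F$ would be the product of a linear and a quadratic form modulo $p$. These have a common non-trivial zero over $\FF_p$, and such a zero satisfies neither (M1) nor (M2). If $f_0(\xi)$ is a unit for some $\xi\in\ZZ_p^2$, the corresponding point has the same reduction as $P$, and we are done. If not, then $p=2$ and $f_0\equiv\xi_1\xi_2(\xi_1+\xi_2)$. In that case the reduction of $C_P$ is singular only at the reduction of $P$, so each of its points is a non-singular zero of $F$.
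\end{proof}

Let $g$ be as in Theorem~\ref{Th3} and let $n\in\ZZ$. Since $D$ is unirational over $\QQ$, its rational points are Zariski dense. Take $P\in D(\QQ)$ on no line of $D$, and such that its tangent plane contains neither of the exceptional points of Lemma~\ref{real}. This plane meets $\Lambda$ in a real point of $C_P$ which is different from $P$ and lies in $D^+$. By Lemma~\ref{smoothred} and weak approximation on $\PP^1$, there is $Q_0\in C_P(\QQ)\cap D^+$ with non-singular reduction at every $p\in S_g$.

Represent $Q_0$ by a primitive vector. For $p\in S_g$, condition (M1) gives a point of $H_{Q_0}(\ZZ_p)$ at which $q_{Q_0}$ is a unit. Translating it by a multiple of $Q_0$, as in Lemma~\ref{cosets}, we obtain a point of $\V_n(\ZZ_p)$ which is non-singular on $V_n\cap H_{Q_0}$. Proposition~\ref{Key} now shows that $\V_n(\ZZ)\ne\emptyset$, which proves Theorem~\ref{Th3}.

\medskip
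We finish with Corollary~\ref{Cor}. First we check that the general polynomials contain a dense Zariski open set, so that they have density one. Condition (G1) is open and holds for the Fermat surface. For a fixed non-singular $F$, condition (G3) removes $27$ hyperplanes from the space of forms $F_2$. Condition (G4) holds after adding a generic linear form to $g$. For (G2), fix $Q$ and $\lambda_Q$. Then $q_Q$ ranges over all polynomials of degree at most two in two variables, and those of rank at most one have codimension $3>\dim D$.

Next, $g$ can fail to have mild reduction at an odd prime in only two ways. Either $q_Q$ is the zero polynomial at a non-singular zero of $F$, which imposes $1+6$ conditions for fixed $Q\in\PP^3$. Or $F$ has a singular zero whose tangent cone has rank at most $2$, which imposes $4+1$ conditions. In both cases $g$ reduces into a fixed subscheme of codimension at least $2$. By Ekedahl's sieve \cite{Eke91} (see also \cite[\S3]{BBL16}), the polynomials with mild reduction everywhere have density $\prod_p\sigma_p$, where $\sigma_p$ is the proportion of polynomials over $\FF_p$ satisfying the condition.

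A given point $Q\in\PP^3(\FF_p)$ is a zero of $F$ with probability $1/p$, and it is then singular with probability $p^{-3}$. In the non-singular case $q_Q$ is uniformly distributed, so (M1) fails with probability $\tau_p$, where $\tau_2=2^{-4}$ and $\tau_p=p^{-6}$ for odd $p$. In the singular case the tangent cone is uniformly distributed among the $p^6$ ternary quadratic forms, of which $1+(p-1)\binom{p^2+p+2}{2}$ are zero or reducible. Summing over $Q$, we get
\[
1-\sigma_p\le\frac{p^3+p^2+p+1}{p}\left((1-p^{-3})\tau_p+p^{-9}\left(1+(p-1)\binom{p^2+p+2}{2}\right)\right).
\]
The right side is less than $0.835$ for $p=2$, less than $0.142$ for $p=3$, and less than $p^{-2}$ for $p\ge5$. Therefore
\[
\prod_p\sigma_p>0.165\cdot0.858\cdot\frac9{\pi^2}>0.128.
\]
By \cite{BZ26}, the forms $F$ with no non-trivial rational zero have upper density less than $0.001$. Theorem~\ref{Th3} thus applies to a set of polynomials of lower density greater than $0.127>1/8$, and Corollary~\ref{Cor} follows.

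\begin{thebibliography}{CTWX20}

\bibitem[Ber23]{Ber23} C. Bernert, \emph{Small solutions to homogeneous and inhomogeneous cubic equations}, arXiv:2310.02039.

\bibitem[BBL16]{BBL16} M. J. Bright, T. D. Browning and D. Loughran, \emph{Failures of weak approximation in families}, Compos. Math. \textbf{152} (2016).

\bibitem[BHB09]{BHB09} T. D. Browning and D. R. Heath-Brown, \emph{Integral points on cubic hypersurfaces}, in: Analytic Number Theory: Essays in Honour of Klaus Roth, Cambridge Univ. Press, 2009.

\bibitem[BZ26]{BZ26} T. D. Browning and A. Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

\bibitem[CG72]{CG72} C. H. Clemens and P. A. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. \textbf{95} (1972).

\bibitem[CTWX20]{CTWX20} J.-L. Colliot-Th\'el\`ene, D. Wei and F. Xu, \emph{Brauer--Manin obstruction for Markoff surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020).

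\bibitem[CTW12]{CTW12} J.-L. Colliot-Th\'el\`ene and O. Wittenberg, \emph{Groupe de Brauer et points entiers de deux familles de surfaces cubiques affines}, Amer. J. Math. \textbf{134} (2012).

\bibitem[CTX09]{CTX09} J.-L. Colliot-Th\'el\`ene and F. Xu, \emph{Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms}, Compos. Math. \textbf{145} (2009).

\bibitem[CZ17]{CZ17} P. Corvaja and U. Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. \textbf{286} (2017).

\bibitem[Eke91]{Eke91} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991).

\bibitem[FI10]{FI10} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc. Colloq. Publ. \textbf{57}, 2010.

\bibitem[GS22]{GS22} A. Ghosh and P. Sarnak, \emph{Integral points on Markoff type cubic surfaces}, Invent. Math. \textbf{229} (2022).

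\bibitem[Gre26]{Gre26} B. Grechuk, \emph{Cubic Diophantine equations: integer solutions beyond direct search}, arXiv:2612.06358.

\bibitem[Gun13]{Gun13} F. Gundlach, \emph{Integral Brauer--Manin obstructions for sums of two squares and a power}, J. Lond. Math. Soc. \textbf{88} (2013).

\bibitem[GM84]{GM84} R. Gupta and M. R. Murty, \emph{A remark on Artin's conjecture}, Invent. Math. \textbf{78} (1984).

\bibitem[Har19]{Har19} Y. Harpaz, \emph{Integral points on log K3 surfaces}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[HB86]{HB86} D. R. Heath-Brown, \emph{Artin's conjecture for primitive roots}, Quart. J. Math. Oxford \textbf{37} (1986).

\bibitem[Iwa72]{Iwa72} H. Iwaniec, \emph{Primes of the type $\phi(x,y)+A$ where $\phi$ is a quadratic form}, Acta Arith. \textbf{21} (1972).

\bibitem[Kol02]{Kol02} J. Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu \textbf{1} (2002).

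\bibitem[LM21]{LM21} D. Loughran and V. Mitankin, \emph{Integral Hasse principle and strong approximation for Markoff surfaces}, Int. Math. Res. Not. (2021), 14086--14122.

\bibitem[Mit17]{Mit17} V. Mitankin, \emph{Failures of the integral Hasse principle for affine quadric surfaces}, J. Lond. Math. Soc. \textbf{95} (2017).

\bibitem[Mit20]{Mit20} V. Mitankin, \emph{Integral points on generalised affine Ch\^atelet surfaces}, Bull. Sci. Math. \textbf{159} (2020).

\bibitem[Mor52]{Mor52} L. J. Mordell, \emph{The congruence $ax^3+by^3+c\equiv0\pmod{xy}$, and integer solutions of cubic equations in three variables}, Acta Math. \textbf{88} (1952).

\bibitem[MM87]{MM87} M. R. Murty and V. K. Murty, \emph{A variant of the Bombieri--Vinogradov theorem}, in: Number Theory (Montreal, 1985), CMS Conf. Proc. \textbf{7}, Amer. Math. Soc., 1987.

\bibitem[San22]{San22} T. Santens, \emph{Integral points on affine quadric surfaces}, J. Th\'eor. Nombres Bordeaux \textbf{34} (2022).

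\bibitem[Ser08]{Ser08} J.-P. Serre, \emph{Topics in Galois Theory}, 2nd ed., A K Peters, 2008.

\bibitem[SD01]{SD01} P. Swinnerton-Dyer, \emph{Weak approximation and $R$-equivalence on cubic surfaces}, in: Rational Points on Algebraic Varieties, Progr. Math. \textbf{199}, Birkh\"auser, 2001.

\end{thebibliography}
\end{document}
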